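\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Di}{Div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\BR}{\mathbf R}
\newcommand{\Bv}{\mathbf v}
\newcommand{\Bf}{\mathbf f}
\newcommand{\Bn}{\mathbf n}
\newcommand{\Be}{\mathbf e}
\newcommand{\BD}{\mathbf D}
\newcommand{\BT}{\mathbf T}
\newcommand{\CH}{\mathcal H}
\newcommand{\CS}{\mathcal S}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}

\begin{document}

\title[Breakup without surface tension]
{Finite-time breakup for the Navier-Stokes equations with a free surface and no surface tension}
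\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an incompressible viscous fluid in three dimensions that lies on a rigid plane and has a free upper surface. We prove that a drop can detach from such a layer in finite time without any surface tension. The solution starts from the flat state at rest and is smooth until the breakup, when its velocity becomes unbounded. It is driven by a body force that is smooth up to and including the singular time, vanishes to infinite order at the singular point, and can be taken arbitrarily small. The mechanism is swirl, and the proof rests on a self-similar solution of a reduced equation for a spinning thread. With surface tension, the same construction gives a continuum of pinch-off exponents, all different from that of Eggers' law.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper asks whether a layer of Newtonian fluid can be torn in two in finite time when its free surface carries no surface tension. Saito \cite{Saito} proved that such a layer, without gravity, has a global solution in the maximal $L_p$-$L_q$ regularity class if the initial velocity is small. The flow map is then a diffeomorphism for all time. We show that in three dimensions, under a smooth body force, the fluid can instead split into two components.

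The setting is the following. At time $0$ the fluid is at rest in the layer $\Omega=\BR^2\times(0,d)$, whose top is $\Gamma$ and whose bottom is $S$. The unknowns are a flow map $\Theta$, a velocity $\Bv$, and a pressure $\pi$. With $\Omega(t)=\Theta(\Omega,t)$ and $\Gamma(t)=\Theta(\Gamma,t)$, they satisfy
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_t\Theta=\Bv\circ\Theta &&\text{in $\Omega$},\\
&\pa_t\Bv+(\Bv\cdot\nabla)\Bv-\Di\BT(\Bv,\pi)=\Bf,\quad \di\Bv=0&&\text{in $\Omega(t)$},\\
&\BT(\Bv,\pi)\Bn=-\sigma H\Bn&&\text{on $\Gamma(t)$},\\
&\Bv=0&&\text{on $S$},\\
&\Theta|_{t=0}=\mathrm{id},\quad \Bv|_{t=0}=0&&\text{in $\Omega$}.
\end{aligned}\right.
\end{equation}
Here $\BT(\Bv,\pi)=\mu\BD(\Bv)-\pi\mathbf I$ with $\mu>0$ and $\BD(\Bv)=\nabla\Bv+(\nabla\Bv)^{\mathsf T}$. The vector $\Bn$ is the outer unit normal, and $H=\di_{\Gamma(t)}\Bn$. Our main interest is the case $\sigma=0$ of \cite{Saito}, but we allow any surface tension $\sigma\ge0$.

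We next review earlier work and explain the idea of the proof.

\emph{Regular solutions.} For local solvability we refer to Beale \cite{Beale81}, Abels \cite{Abels}, and Shibata \cite{Shibata}. For global solvability near equilibrium we refer to Beale \cite{Beale84}, Guo and Tice \cite{GT}, and Saito \cite{Saito}.

\emph{Singularities.} Castro, C\'ordoba, Fefferman, Gancedo, and G\'omez-Serrano \cite{CCFGG} and Coutand and Shkoller \cite{CS} constructed splash singularities for $\sigma=0$, and Giga and Gu \cite{GG} did so for $\sigma>0$. In a splash, two regular parts of the surface meet from the outside, and the velocity stays bounded. For the inviscid problem, Luo and Yang \cite{LY} constructed collapsing cavities.

It is now also known that a smooth force can produce blow-up for the Navier-Stokes equations in $\BR^3$; see Lei and Ren \cite[Corollary 1.3]{LR} and the original work cited there. Those solutions have compact support and can be placed inside $\Omega$, but then they leave the surface at rest. In none of these examples does the fluid come apart.

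\emph{Breakup.} The pinch-off of a viscous thread is classically attributed to surface tension. In the similarity solutions of Eggers \cite{Eggers} and Papageorgiou \cite{Pap} for one-dimensional models, the neck radius is proportional to $\sigma(T-t)/\mu$; see Renardy \cite{Ren} for rigorous results on such a model. For $\sigma=0$ these models exclude breakup \cite{HR,FKT}.

The reason is simple. Describe a periodic slender thread by the height $z(m,t)$ of the cross-section with mass coordinate $m$, so that $A=1/z_m$ is its squared radius. The standard model is $z_{tt}=3\mu(A^2z_{mt})_m+f$, that is, $(z_t+3\mu A_m)_t=f$. If $f$ is bounded, the maximum principle bounds $z_t$. Hence $A_m=\pa_z\log A$ stays bounded, and $A$ cannot vanish.

Our key idea is to let the thread spin about its axis. The pressure in a spinning cross-section is negative, and produces a tension proportional to the square of the circulation. A neck spins faster than its surroundings, so viscosity removes circulation from it. The tension is then larger on both sides of the neck, and it pulls fluid out of the neck. We find a regime in which the circulation tends to a nonzero constant and this feedback dominates both the extensional viscosity and the surface tension. It is governed by
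\begin{equation}\label{red}
z_{ttt}+K\,(z_m^{-2})_{mmm}=0\qquad(K>0).
\end{equation}
We construct a self-similar solution of \eqref{red} that pinches, and correct it to all orders in the full equations. The remaining error is the force.

Several ingredients come from earlier work. The linear instability of a rotating column is due to Hocking \cite{Hocking}, and one-dimensional equations for spinning jets were studied by Eggers and Brenner \cite{EB}. One contribution to $K$ is an analogue of Taylor dispersion \cite{Taylor}. Obtaining a smooth force as the error of an increasingly accurate approximation is a strategy used by C\'ordoba and Mart\'inez-Zoroa \cite{CM} and in the forced blow-up results mentioned above. We have not found equation \eqref{red} or its singular solutions in the literature.

The rest of the paper is arranged as follows. Section \ref{sec:main} fixes the notation and states the results. Section \ref{sec:pre} collects the equations in mass coordinates and some elementary lemmas. Section \ref{sec:profile} solves \eqref{red}. Section \ref{sec:flat} corrects that solution to all orders, and Section \ref{sec:proof} attaches it to the layer.

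\section{Notation and main results}\label{sec:main}

\subsection{Notation}
We write $x=(x',x_3)$ and use cylindrical coordinates $(r,\vartheta,x_3)$ with unit vectors $\Be_r,\Be_\vartheta,\Be_3$. The subscripts $s,m,t$ denote partial derivatives. We write $f\asymp g$ if $f/g$ lies between two positive constants. For $0<\beta\le1/4$ we set
\[
\alpha=3-4\beta,\qquad \delta=\alpha+\beta=3-3\beta,\qquad \ep=1-2\beta .
\]
Thus $\alpha=1+2\ep$ and $\ep\ge1/2$.

Let $\Pi=\{(m,t)\in\BR^2\mid t\le0\}\setminus\{(0,0)\}$. A smooth function on $\Pi$ is understood to be smooth up to $t=0$. It is \emph{homogeneous of degree $\la$} if $f(c^\delta m,ct)=c^\la f(m,t)$ for all $c>0$. The relation $m^2\rho^{-2\delta}+t^2\rho^{-2}=1$ defines a smooth positive function $\rho$ on $\Pi$, which is even in $m$ and homogeneous of degree $1$.

A solution of \eqref{NS} is \emph{smooth on $[0,T)$} if $\Theta$, $\Bv$, $\pi$ are $C^\infty$ up to the boundary for $0\le t<T$, and each $\Theta(\cdot,t)$ is an embedding of $\overline\Omega$.

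\subsection{Main results}

\begin{theo}\label{theo:main}
There is an absolute constant $\beta_0\in(0,1/4]$ with the following property. Let $d,\mu>0$, $\sigma\ge0$, $\kappa\ne0$, and $0<\beta<\beta_0$. Then there exist $T>0$, a point $x_*=(0,0,h)$ with $h>d$, a compactly supported force $\Bf\in C^\infty(\BR^3\times[0,T])^3$, and a solution of \eqref{NS}, smooth on $[0,T)$, such that the following hold.
\begin{enumerate}[$(1)$]
\item The force and all its derivatives vanish at $(x_*,T)$.
\item The surface stays above $\{x_3=d/2\}$. Outside a fixed bounded set the layer stays flat and at rest. Away from $x_*$, the surface, $\Bv$, and $\pi$ extend smoothly to $t=T$.
\item There is $\ell>0$ such that, for $t\le T$ close to $T$, the part of $\Omega(t)$ in the slab $|x_3-h|\le\ell$ is $\{r<a(x_3,t)\}$, where
\[
a(x_3,t)\asymp\big(T-t+|x_3-h|^{1/\beta}\big)^{\frac32-2\beta}.
\]
The limit domain at $t=T$ has two components, a bounded drop and the rest of the layer. Their closures meet only at $x_*$.
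\item As $t\to T$,
\[
\|\Bv(t)\|_{L_\infty(\Omega(t))}\asymp(T-t)^{-\frac32+2\beta}.
\]
On the free surface, $r\,\Bv\cdot\Be_\vartheta\to\mu\kappa$ as $(x,t)\to(x_*,T)$.
\item Suppose that $\sigma=0$. Given an integer $n\ge0$ and $1<p,q<\infty$ with $2/p+3/q<3$, one can arrange that $\|\Bf\|_{C^n(\BR^3\times[0,T])}+\|\Bf\|_{L_p((0,T),L_q(\BR^3))}$ is arbitrarily small.
\end{enumerate}
\end{theo}

\begin{rema}
(1) For $\sigma=0$ the Lagrangian velocity and pressure belong to the maximal $L_p$-$L_q$ regularity class of \cite{Saito} on $(0,T')$ for every $T'<T$. If $2/p+3/q<1$, they do not belong to it on $(0,T)$, because velocities in that class are bounded. The smallness in (5) is obtained with a large $T$ and a large support, so it does not conflict with the exponentially weighted estimates of \cite{Saito}.

(2) For $\sigma>0$ the exponents $\frac32-2\beta>1$ fill an interval. Hence the linear law for the neck radius is not a consequence of the equations with a smooth force, however small the limiting circulation $2\pi\mu|\kappa|$ is.

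(3) We do not prove breakup with $\Bf=0$, and we make no claim of stability. In fact, perturbations of a uniform thread with wavenumber $\xi$ grow under \eqref{red} at a rate proportional to $|\xi|^{4/3}$. The construction has no two-dimensional version.
\end{rema}

The leading term of the solution is provided by the next theorem.

\begin{theo}\label{theo:profile}
There is $\beta_0\in(0,1/4]$ such that, for all $0<\beta<\beta_0$ and $K>0$, equation \eqref{red} has a solution $z^0\in C^\infty(\Pi)$ that is odd in $m$, is homogeneous of degree $\beta$, and satisfies $z^0_m>0$ on $\Pi$.
\end{theo}

\section{Preliminaries}\label{sec:pre}

If $(\Bv,\pi,\Bf)$ solves \eqref{NS} with viscosity $1$ and surface tension $\sigma/\mu^2$, then $(\mu\Bv,\mu^2\pi,\mu^2\Bf)(x,\mu t)$ solves it with $\mu$ and $\sigma$. We therefore take $\mu=1$. Until the neck is attached to the layer, we place the singular point at $x=0$, $t=0$.

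\subsection{The equations in mass coordinates}
Let $z(m,t)$ be smooth with $z_m>0$, and put $A=1/z_m$. We define coordinates $(s,m)$ by
\[
r^2=sA(m,t),\qquad x_3=z(m,t).
\]
The fluid occupies $\{s<1\}$. Let $\psi,\omega,\pi$ be smooth functions of $(s,m,t)$ for $0\le s\le2$, with $\psi=0$ at $s=0$ and at $s=1$. We set
\begin{gather}
\Bv=re\,\Be_r+r\omega\,\Be_\vartheta+w\,\Be_3,\quad
w=z_t+\frac{\psi_s}A,\quad
e=\frac12\Big(\frac{A_t+A_m\psi_s}{A}-\frac{\psi_m}s\Big),\label{vel}\\
D_t=\pa_t+\psi_s\pa_m-\psi_m\pa_s,\qquad D_3=A\pa_m-A_ms\pa_s,\notag\\
L=\frac4A(s\pa_s^2+2\pa_s)+D_3^2,\qquad \Sigma=D_3e+\frac{2w_s}A,\qquad N=2D_3w-\pi .\notag
\end{gather}
With $a=A^{1/2}$, the mean curvature of $\{s=1\}$ is
\begin{equation}\label{H}
H=a^{-1}W^{-1/2}-W^{-3/2}D_3^2a,\qquad W=1+\tfrac14AA_m^2 .
\end{equation}
We introduce the interior errors
\begin{align*}
R_1&=D_te+e^2-\omega^2+2\pi_s/A-Le,\\
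R_2&=D_t\omega+2e\omega-L\omega=(sA)^{-1}D_t(sA\omega)-L\omega,\\
R_3&=D_tw-2(s\Sigma)_s-D_3N,
\end{align*}
and the boundary errors, evaluated at $s=1$,
\begin{gather*}
b_1=2e+4e_s-\pi-\tfrac12AA_m\Sigma+\sigma H,\\
b_2=4\omega_s-AA_mD_3\omega,\qquad b_3=2\Sigma-A_m(N+\sigma H).
\end{gather*}
The following lemma is verified in the appendix.

\begin{lemm}\label{lemm:coord}
The field $\Bv$ is smooth and solenoidal, and the surface $\{s=1\}$ moves with it. One has
\begin{equation}\label{res}
\pa_t\Bv+(\Bv\cdot\nabla)\Bv-\Di\BT(\Bv,\pi)=rR_1\Be_r+rR_2\Be_\vartheta+R_3\Be_3 .
\end{equation}
The stress condition in \eqref{NS} holds on $\{s=1\}$ if and only if $b_1=b_2=b_3=0$. Moreover,
\begin{align}
M_2&:=\int_0^1sAR_2\,ds+b_2=\pa_t\int_0^1sA\omega\,ds+\pa_m\int_0^1s\big(A\omega\psi_s-A^2D_3\omega\big)\,ds,\label{M2}\\
M_3&:=\int_0^1R_3\,ds+b_3=z_{tt}+\pa_m\int_0^1\Big(\frac{\psi_s^2}A-AN\Big)\,ds-\sigma HA_m .\label{M3}
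\end{align}
\end{lemm}

\subsection{An irregular singular point}

\begin{lemm}\label{lemm:ode}
Let $n\ge0$, and let $c,g\in C^n([0,\tau_1])$ be complex-valued with $\operatorname{Re}c>0$. Then $\tau^4y'+cy=g$ has exactly one bounded solution on $(0,\tau_1]$. It satisfies
\begin{equation}\label{odebd}
|y(\tau)|\le\max_{[0,\tau]}\frac{|g|}{\operatorname{Re}c}.
\end{equation}
It belongs to $C^n([0,\tau_1])$, with a bound depending only on $n$, $\tau_1$, $\min\operatorname{Re}c$, and the $C^n$ norms of $c$ and $g$.
\end{lemm}

\begin{proof}
Nonzero solutions of the homogeneous equation are unbounded near $0$. The function
\[
y(\tau)=\int_0^\tau\exp\Big(-\int_{\tau'}^\tau\frac{c(x)}{x^4}\,dx\Big)\frac{g(\tau')}{\tau'^4}\,d\tau'
\]
is a solution and satisfies \eqref{odebd}. Applying \eqref{odebd} to $y-g(0)/c(0)$ shows that $y$ is continuous at $0$. This proves the case $n=0$.

Let $n\ge1$. Applying \eqref{odebd} to $y-g/c$ gives $y-g/c=O(\tau^4)$, so $y'$ is bounded. It solves $\tau^4y''+(c+4\tau^3)y'=g'-c'y$. The case $n-1$, applied first to $y$ and then to $y'$, completes the induction.
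\end{proof}

\subsection{Formal series}
Let $\CH^\la$ be the space of finite sums of functions $f(m,t)\,s^i(\log\rho)^n$, where $f\in C^\infty(\Pi)$ is homogeneous of degree $\la$ and $i,n\ge0$ are integers. Let $\CS^\la$ be the space of formal sums $\sum_if_i$ with $f_i\in\CH^{\la_i}$ and $\la\le\la_0<\la_1<\dots\to\infty$.

Then $\CS^\la\CS^{\la'}\subset\CS^{\la+\la'}$. The operators $\pa_t$ and $\pa_m$ lower the index by $1$ and by $\delta$. The index is preserved by $\pa_s$, by integration and evaluation in $s$, and by division by $s$ of a series that vanishes at $s=0$. If the first term of a series is a positive homogeneous function of $(m,t)$, its real powers are defined by the binomial series.

Consider smooth functions of $(s,m,t)$, defined for $0\le s\le2$ and $(m,t)\in\Pi$ with $\rho$ small. Such a function is \emph{flat} if it and each of its derivatives are $O(\rho^n)$ for every $n$. We write $f\sim\sum f_i$ if, for each derivative $\pa$ and each $n$, we have $\pa(f-\sum_{i\le I}f_i)=O(\rho^n)$ for all large $I$. By Leibniz's rule and Taylor's formula, this relation is compatible with all the operations above.

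\begin{lemm}\label{lemm:series}
\begin{enumerate}[$(1)$]
\item For every $\sum f_i\in\CS^\la$ there are cut-off functions $\chi_i$ such that $\sum\chi_i(\rho)f_i\sim\sum f_i$.
\item Let $\la\ne0$. Let $g\in\CH^{\la-\delta}$ be odd in $m$ and $\tilde g\in\CH^{\la-1}$ be even in $m$, both independent of $s$, with $g_t=\tilde g_m$. Then there is an even $\gamma\in\CH^\la$, independent of $s$, with $\gamma_m=g$ and $\gamma_t=\tilde g$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) This is Borel's construction. Fix $\chi\in C_0^\infty((-1,1))$ equal to $1$ near $0$, and let $\chi_i(\rho)=\chi(\rho/\rho_i)$. Since $\delta<3$, the derivatives of $\chi_if_i$ of order at most $n$ are bounded by $C_{i,n}\rho^{\la_i-3n-1}$, uniformly in $\rho_i\le1$. So we can choose $\rho_i\to0$ such that they are at most $2^{-i}\rho^n$ whenever $4n+2\le\la_i$. The claim follows.

(2) Since $\Pi$ is simply connected, there is a smooth primitive $\gamma$, and it is even. Let $\mathsf E=\delta m\pa_m+t\pa_t$. A function in $C^\infty(\Pi)$ belongs to $\CH^\la$ if and only if a power of $\mathsf E-\la$ annihilates it. For large $n$, both first derivatives of $(\mathsf E-\la)^n\gamma$ vanish. As $\la\ne0$, adding a suitable constant to $\gamma$ gives $(\mathsf E-\la)^n\gamma=0$.
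\end{proof}

\section{Proof of Theorem \ref{theo:profile}}\label{sec:profile}

{\bf Step 1.} We first reduce \eqref{red} to an ordinary differential equation. Put $k=\beta/\delta$ and $\nu=k(k+\frac23)$, so that $\nu\to0$ as $\beta\to0$. Let
\[
\mathsf p(X)=(X-k)\big(X+\tfrac13\big)\big(X+\tfrac23+k\big)=X^3+X^2+\big(\tfrac29-\nu\big)X-\tfrac\nu3 .
\]
For $t<0$ we look for $z=c\,(-t)^\beta Z(\eta)$, where $\eta=m(-t)^{-\delta}$ and $c>0$. Then
\begin{equation}\label{zttt}
z_{ttt}=c\,\delta^3(-t)^{\beta-3}J(\eta),\qquad J:=\mathsf p(\eta\pa_\eta)Z .
\end{equation}
Since $2\alpha-3\delta=\beta-3$, equation \eqref{red} becomes
\begin{equation}\label{ZB}
Z'=B^{-1/2},\qquad B'''=-2\Lambda J,\qquad\text{where }\Lambda=\frac{c^3\delta^3}{2K}.
\end{equation}
Any $\Lambda>0$ is obtained by a choice of $c$. The quantity $J$ is a smooth function of $(\eta,Z,B,B',B'',\nu)$ for $B>0$, so \eqref{ZB} is a regular system. We solve it for $\Lambda,\nu\ge0$ with
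\[
Z(0)=0,\quad B(0)=1,\quad B'(0)=0,\quad B''(0)=2 .
\]
Then $Z$ is odd and $B$ is even.

For $\eta>0$ let a dot denote $\eta\pa_\eta$, and set
\[
y=\dot Z=\eta B^{-1/2},\quad X=\frac{\dot y}y=1-\frac{\dot B}{2B},\quad
j=-\frac{\eta^3B'''}{2B}=\Lambda\eta y^2J,\quad E=\Lambda\eta y^3 .
\]
Differentiating $B=\eta^2y^{-2}$ three times, and writing out $J$, we obtain
\begin{gather}
\ddot X+(3-6X)\dot X+2X(1-X)(1-2X)=j,\label{X}\\
j=E\Big(\dot X+X^2+X+\frac29-\nu-\frac{\nu Z}{3y}\Big).\label{jalg}
\end{gather}
Furthermore, $\dot J=\mathsf p(\eta\pa_\eta)y=y\,\big(\ddot X+(3X+1)\dot X+\mathsf p(X)\big)$. Eliminating $\ddot X$ by \eqref{X} gives
\begin{gather}
\frac{dj}{d\log\eta}=(1+2X)j+E(j-\Phi),\qquad \dot E=(1+3X)E,\label{jdot}\\
\Phi:=2\dot X+\tfrac{16}9X+\tfrac\nu3+\nu X-9X\dot X-7X^2+3X^3 .\notag
\end{gather}

{\bf Step 2.} We claim that there is $j_0\in(0,1/100)$ with the following property. Suppose that $\nu\le j_0^2$, that $|X|+|\dot X|\le j_0^2$ at a point $\eta_1$, and that $|j|\le j_0$ on $[\eta_1,\eta']$. Then
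\begin{equation}\label{trap}
|X|\le j_0,\qquad|\dot X|\le j_0,\qquad|\Phi|<j_0\qquad\text{on $[\eta_1,\eta']$}.
\end{equation}

As long as $|X|,|\dot X|\le j_0$, equation \eqref{X} reads $\ddot X+3\dot X+2X=j+O(j_0^2)$. In the variable $\xi=\log\eta$ its Green function is $G(\xi)=e^{-\xi}-e^{-2\xi}$. One has
\[
\int_0^\infty|G|\,d\xi=\int_0^\infty|G'|\,d\xi=\frac12,\qquad
\int_0^\infty\Big|2G'+\frac{16}9G\Big|\,d\xi=\frac29\int_0^1|10x-1|\,dx=\frac{41}{45}.
\]
Hence $|X|,|\dot X|\le\frac12j_0+Cj_0^2$ and $|\Phi|\le\frac{41}{45}j_0+Cj_0^2$, with an absolute constant $C$. For small $j_0$, a continuity argument proves \eqref{trap}.

The claim has two consequences. The solution can be continued as long as $|j|\le j_0$, because the bounds on $X$ and $\dot X$ control $\log B$, $B'$, and $B''$ on bounded intervals. Also, by \eqref{jdot}, $j$ crosses the level $\pm j_0$ transversally when it first reaches it.

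{\bf Step 3.} We now shoot in $\Lambda$. For $\Lambda=0$ we have
\[
B=1+\eta^2,\qquad Z=\operatorname{arsinh}\eta,\qquad X=(1+\eta^2)^{-1},\qquad j=0 .
\]
In particular, $X,\dot X\to0$ and $Z/y\to\infty$ as $\eta\to\infty$. By continuous dependence we can fix $\eta_1,\Lambda_1>0$ such that, for $0\le\Lambda\le\Lambda_1$ and $0\le\nu\le j_0^2$, the solution exists on $[0,\eta_1]$ and satisfies $|X|+|\dot X|<j_0^2$ and $|j|<j_0$ at $\eta_1$.

Let $I$ be the maximal interval starting at $\eta_1$ on which $|j|<j_0$. Let $O_\pm$ be the set of $(\Lambda,\nu)\in(0,\Lambda_1]\times[0,j_0^2]$ for which $I$ is bounded and $j=\pm j_0$ at its right end. These two sets are disjoint, and they are relatively open by Step 2. If $\Lambda>0$ and $I$ is unbounded, then $E\to\infty$ by \eqref{jdot}.

If $\nu=0$, then \eqref{jalg} and \eqref{trap} give $j\ge E/9$ on $I$. Thus $(\Lambda_1,0)\in O_+$. Hence there is $\nu_0>0$ such that $(\Lambda_1,\nu)\in O_+$ for all $\nu<\nu_0$. We choose $\beta_0\le1/4$ such that $\beta<\beta_0$ implies $\nu<\nu_0$.

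Fix $\nu\in(0,\nu_0)$. We show that $(\Lambda,\nu)\in O_-$ for small $\Lambda>0$. By comparison with the case $\Lambda=0$, there is then a point $\eta_2\in I$ at which
\[
Z/y>1/\nu\qquad\text{and}\qquad4|X|+|\dot X|<\nu .
\]
Suppose that $Z/y\ge1/\nu$ on $[\eta_2,\eta]\subset I$. Then \eqref{jalg} gives $j\le-E/18$ there, so $B'''>0$. The function $XB=B-\eta B'/2$ has second derivative $-\eta B'''/2$, and is therefore concave on this interval. Since $\eta(XB)'=(\dot X+2X(1-X))B$ and $\dot B\ge B$, we get
\[
X(\eta)B(\eta)<\nu B(\eta_2)\,\eta/\eta_2\le\nu B(\eta).
\]
Thus $X(\eta)<\nu$. But $\eta\pa_\eta(Z/y)=1-XZ/y$, which is then positive if $Z/y=1/\nu$. So $Z/y$ never returns to $1/\nu$, and $j\le-E/18$ on all of $I\cap[\eta_2,\infty)$. This proves that $(\Lambda,\nu)\in O_-$.

Since $(0,\Lambda_1]$ is connected, there is $\Lambda$ with $(\Lambda,\nu)\notin O_+\cup O_-$. For this $\Lambda$ the solution is global, and $|j|,|X|\le j_0$ on $[\eta_1,\infty)$.

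{\bf Step 4.} It remains to prove smoothness up to $t=0$. From $|X|\le j_0$ we get $y\ge C^{-1}\eta^{-j_0}$, and hence $J=j/(\Lambda\eta y^2)=O(\eta^{-1+2j_0})$. The exponent $-1+2j_0$ lies below all roots of $\mathsf p$. Variation of constants in $\mathsf p(\eta\pa_\eta)Z=J$ therefore yields
\[
Z=c_*\eta^k+O(\eta^{-1/3}),\qquad y=kc_*\eta^k+O(\eta^{-1/3}).
\]
Here $c_*>0$, because $Z$ is positive and increasing. It follows that $J=O(\eta^{-1-2k})$.

For $m>0$ write $z=m^k\varphi(\tau)$ with $\tau=-tm^{-1/\delta}$. As $\delta(1+2k)=3-\beta$, formula \eqref{zttt} shows that $\varphi'''$ is bounded near $\tau=0$. So $\varphi\in C^2([0,1])$ and $\varphi(0)=cc_*>0$. At $m=1$, the derivative $z_m=k\varphi-\tau\varphi'/\delta$ is therefore positive up to $\tau=0$.

At $m=1$, the derivative $\pa_m^iz$ is a linear combination of the functions $\tau^l\varphi^{(l)}$ with $l\le i$, and its top coefficient is $(-\delta)^{-i}$. Moreover,
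\[
(z_m^{-2})_{mmm}=-2z_m^{-3}z_{mmmm}+18z_m^{-4}z_{mm}z_{mmm}-24z_m^{-5}z_{mm}^3 .
\]
Thus \eqref{red} takes the form
\[
c_4\tau^4\varphi''''+(1+c_3\tau^3)\varphi'''=g,\qquad c_4=2K\delta^{-4}z_m^{-3}>0,
\]
where $c_3,c_4,g$ are smooth functions of $(\tau,\varphi,\varphi',\varphi'')$. On a short interval $[0,\tau_1]$, Lemma \ref{lemm:ode} applied to $\varphi'''$ shows that $\varphi\in C^{n+2}$ implies $\varphi\in C^{n+3}$. Hence $\varphi$ is smooth up to $\tau=0$. The case $m<0$ follows by oddness, and Theorem \ref{theo:profile} is proved. \qed

\section{A neck with flat errors}\label{sec:flat}

We fix $\kappa\neq0$ and $0<\beta<\beta_0$. Let $z^0$ be given by Theorem \ref{theo:profile} with
\[
K=\frac{\kappa^2}4+\frac{\kappa^4}{384},
\]
and put $A_0=1/z^0_m$. This function is positive, even in $m$, and homogeneous of degree $\alpha$. The goal of this section is the following result.

\begin{prop}\label{prop:flat}
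There are smooth functions $z,\psi,\omega,\pi$, defined for small $\rho$, with $z$ odd in $m$ and $\psi=0$ at $s=0,1$, such that $R_i$ and $b_i$ are flat for $i=1,2,3$. These functions have expansions in formal series, and as $\rho\to0$
\begin{equation}\label{asy}
\begin{gathered}
z=z^0+o(\rho^\beta),\qquad A=A_0(1+o(1)),\qquad A\omega=\kappa+o(1),\\
w=O(\rho^{\beta-1}),\qquad e=O(\rho^{-1}).
\end{gathered}
\end{equation}
\end{prop}

\subsection{The linearized reduced equation}

\begin{lemm}\label{lemm:lin}
Let $\la_0\in\BR$, and let $g\in\CH^{\la_0-3}$ be odd in $m$ and independent of $s$. Then
\begin{equation}\label{lin}
\zeta_{ttt}-2K(A_0^3\zeta_m)_{mmm}=g
\end{equation}
has a solution $\zeta\in\CH^{\la_0}$ that is odd in $m$ and independent of $s$.
\end{lemm}

\begin{proof}
By linearity we may assume that $g=g_0(\log\rho)^n$, with $g_0$ odd and homogeneous. For complex $\la$ we first seek a solution $\zeta_\la$, homogeneous of degree $\la$, with the right-hand side $g_\la=\rho^{\la-\la_0}g_0$.

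For $m>0$ write $\zeta_\la=m^{\la/\delta}\varphi(\tau)$ with $\tau=-tm^{-1/\delta}$. The equation becomes
\[
c_4\tau^4\varphi''''+(1+c_3\tau^3)\varphi'''+\sum_{i=0}^2c_i\tau^i\varphi^{(i)}=-g_\la(1,-\tau).
\]
The $c_i$ are smooth for $\tau\ge0$ and polynomial in $\la$, and $c_4=2K\delta^{-4}A_0^3(1,-\tau)>0$. Prescribe $\mathbf c=(\varphi,\varphi',\varphi'')(0)\in\mathbf C^3$. Then Lemma \ref{lemm:ode} turns the equation into a fixed point problem for $\varphi'''\in C([0,\tau_1])$. By \eqref{odebd} it is a contraction for small $\tau_1$, uniformly for bounded $\la$.

Repeated use of Lemma \ref{lemm:ode} shows that the solution is smooth, with bounds locally uniform in $\la$. It extends to all $\tau\ge0$, since the equation is regular for $\tau>0$. It is unique, so it and all its derivatives are entire functions of $\la$.

For $t<0$ write $\zeta_\la=(-t)^\la F(\eta)$. Then $F$ solves a linear equation of order four that is regular on all of $\BR$. Hence $F$ extends through $\eta=0$, and
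\[
(F(0),F''(0))^{\mathsf T}=\mathsf M(\la)\mathbf c+\mathbf h(\la),
\]
where the $2\times3$ matrix $\mathsf M$ and the vector $\mathbf h$ are entire. If the right-hand side vanishes, then $F$ is odd, and we obtain an odd solution $\zeta_\la\in C^\infty(\Pi)$.

We claim that $\mathsf M(\la)$ has rank $2$ for real $\la<-3\delta$. Let $\Psi$ be the even solution of
\[
2KA_0^3(\eta,-1)\,\Psi''''=\prod_{i=0}^2\big(\delta\eta\pa_\eta-\la-3\delta+i\big)\Psi,\qquad\Psi(0)=1,\quad\Psi''(0)=0 .
\]
The right-hand side is a combination of the functions $\eta^i\Psi^{(i)}$, $0\le i\le3$, with positive coefficients. Hence $\Psi''''>0$ on $[0,\infty)$. The function $\Xi=(-t)^{\la+3\delta}\Psi(\eta)$ satisfies $\Xi_{ttt}=2KA_0^3\Xi_{mmmm}$, so $\Xi_{mmm}$ solves \eqref{lin} for $t<0$ with $g=0$. Its profile $\Psi'''$ is odd and strictly increasing.

On the other hand, for $g=0$ the profiles parametrized by $\mathbf c$ form a three-dimensional space, and they are $O(\eta^{\la/\delta})$ as $\eta\to\infty$. Together with $\Psi'''$ they therefore span the whole four-dimensional solution space. The map $F\mapsto(F(0),F''(0))$ is surjective on that space and annihilates $\Psi'''$. This proves the claim.

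Thus some $2\times2$ minor of $\mathsf M$ is not identically zero, and $\mathsf M\mathbf c+\mathbf h=0$ has a meromorphic solution $\mathbf c(\la)$. We get $\zeta_\la=\rho^\la Y_\la$, where $Y_\la$ is homogeneous of degree $0$ and is meromorphic in $\la$ with values in $C^\infty(\Pi)$. The Laurent coefficients of $\zeta_\la$ at $\la_0$ belong to $\CH^{\la_0}$. The real part of $n!$ times the coefficient of $(\la-\la_0)^n$ solves \eqref{lin}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:flat}}

{\bf Step 1.} We first identify the principal part of the equations. Write
\[
A\omega=\kappa+\gamma(m,t)+\phi(s,m,t),\qquad\int_0^1s\phi\,ds=0 .
\]
For $\la\ge0$, let $\CU^\la$ be the set of
\[
U=(z,\gamma,\psi,\phi)\in\CS^{\beta+\la}\times\CS^{\ep+\la}\times\CS^{\alpha-\beta+\la}\times\CS^{3\ep+\la}
\]
that satisfy the following conditions. The series $z,\gamma$ are independent of $s$, $\psi=0$ at $s=0,1$, and $\int_0^1s\phi\,ds=0$. The series $z,\psi$ are odd in $m$, and $\gamma,\phi$ are even in $m$.

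Let $U\in\CU^0$ with $z-z^0\in\CS^{\beta+1/2}$. Then $A\in\CS^\alpha$ and $A^{-1}\in\CS^{-\alpha}$. The operator $D_3$ lowers the index by $\beta$, and $D_t-\pa_t$ lowers it by $2\beta=1-\ep$. From \eqref{vel} and \eqref{H},
\begin{gather*}
w\in\CS^{\beta-1},\qquad e\in\CS^{-1},\qquad e_s\in\CS^{\ep-1},\qquad
\Sigma-2\psi_{ss}/A^2\in\CS^{2\ep-\delta},\\
AA_m\Sigma\in\CS^{\ep-1},\qquad W-1\in\CS^{3\ep},\qquad H\in\CS^{-\alpha/2}.
\end{gather*}

We \emph{define} $\pi$ by $R_1=0$ and $b_1=0$; these prescribe $\pi_s$ and $\pi|_{s=1}$. The terms $\phi/A$ and $A(Le-D_te-e^2)$ that occur in $\pi_s$ belong to $\CS^{\ep-1}$. Since $-\alpha/2\le-1$, we conclude that
\begin{equation}\label{N}
N=\frac{(\kappa+\gamma)^2}{2A}(1-s)+\tilde N,\qquad\tilde N\in\CS^{-\alpha/2}.
\end{equation}

By \eqref{M2} and \eqref{M3}, the remaining equations $R_2=R_3=b_2=b_3=0$ are equivalent to
\[
\mathcal F(U):=(A^2R_3,\ M_3,\ 2M_2,\ A^2R_2)=0 .
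\]
Let $\CV^\la$ be the subspace of $\CS^{\alpha-\beta+\la}\times\CS^{\ep-\delta+\la}\times\CS^{\ep-1+\la}\times\CS^{3\ep+\la}$ in which the first two components are odd in $m$, the last two are even, and the middle two are independent of $s$. Note that $\ep-\delta=\beta-2$. We split $\mathcal F=P+Q$, where
\begin{equation}\label{P}
\begin{aligned}
P_1&=-4(s\psi_{ss})_s+\tfrac14\kappa^2(1-2s)(A^2)_m,\\
P_2&=z_{tt}-\tfrac12\kappa\gamma_m,\\
P_3&=\gamma_t-2\kappa\int_0^1\psi_m\,ds+\tfrac12\kappa(A^2)_{mm},\\
P_4&=-4(s\phi_{ss}+2\phi_s)+A\gamma_t-\kappa A\psi_m/s+\kappa A^3(A_m/A)_m .
\end{aligned}
\end{equation}
Then $P(U)\in\CV^0$. We check that $Q(U)\in\CV^{1/2}$, using $\alpha/2=\ep+\frac12$ and $\ep\ge\frac12$.
\begin{itemize}
\item The terms of $R_3$ kept in $P_1$ have index $-\delta$. The others come from $D_tw$, $D_3e$, $D_3\tilde N$, and the terms with $\gamma$ in \eqref{N}. They have index at least $\ep-\delta$.
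\item The terms of \eqref{M3} omitted from $P_2$ come from $\sigma HA_m$ and from the $m$-derivatives of $\gamma^2$, $A\tilde N$, and $\psi_s^2/A$. Their indices are $\frac\alpha2-\delta$, $2\ep-\delta$, $\frac\alpha2-\delta$, and $3\ep-\delta$, respectively.
\item The terms of \eqref{M2} omitted from $P_3$ are flux terms with $\gamma+\phi$ in place of $\kappa$. They have index $2\ep-1$.
\item The terms of $A^2R_2$ omitted from $P_4$ are $As^{-1}(D_t-\pa_t)(s\gamma)$, $As^{-1}D_t(s\phi)$, and $-A^2D_3^2((\gamma+\phi)/A)$. They have index at least $4\ep$.
\end{itemize}
The parities are correct because the equations are invariant under $x_3\mapsto-x_3$.

Each of these expressions is a formally convergent sum of terms built from the unknowns and from powers of $z_m$ by the operations of Section \ref{sec:pre}. The count above holds for each term separately. Replacing $U$ by $U+V$, where $V\in\CU^\la$ and $\la\ge1/2$, changes each term by a series whose index is higher by $\la$. Hence
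\begin{equation}\label{Q}
Q(U+V)-Q(U)\in\CV^{\la+1/2}.
\end{equation}

{\bf Step 2.} We solve $P(U^0)=0$. The map $\psi\mapsto(s\psi_{ss})_s$ is a bijection from the polynomials in $s$ that vanish at $0$ and $1$ onto all polynomials. The map $\phi\mapsto s\phi_{ss}+2\phi_s$ is a bijection from the polynomials with $\int_0^1s\phi\,ds=0$ onto all polynomials. In particular, $P_1=0$ means that
\begin{equation}\label{psi}
\psi=\frac{\kappa^2}{96}(A^2)_m\big((1-s)^3-(1-s)\big),\qquad\text{so that}\quad\int_0^1\psi\,ds=-\frac{\kappa^2}{384}(A^2)_m .
\end{equation}
The equations $P_2=P_3=0$ then read
\[
\gamma_m=\frac2\kappa z_{tt},\qquad\gamma_t=-\frac{2K}\kappa(A^2)_{mm}.
\]
Their compatibility condition is exactly \eqref{red}. We take $z=z^0$, obtain $\gamma$ from Lemma \ref{lemm:series} (2), and solve $P_4=0$ for $\phi$. This gives $U^0\in\CU^0$ with $P(U^0)=0$.

{\bf Step 3.} We show that the linearization $P'(U^0)$ maps $\CU^\la$ onto $\CV^\la$ for every $\la>0$. Let $(g_1,\dots,g_4)\in\CV^\la$, and denote the unknown by $(\zeta,\hat\gamma,\hat\psi,\hat\phi)$. The variation of $A^2$ is $-2A_0^3\zeta_m$.

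By the first equation, $\hat\psi$ equals the expression \eqref{psi} with $-2A_0^3\zeta_m$ in place of $A^2$, plus a series determined by $g_1$. The next two equations then become
\[
\hat\gamma_m=\frac2\kappa(\zeta_{tt}-g_2),\qquad\hat\gamma_t=\frac{4K}\kappa(A_0^3\zeta_m)_{mm}+\tilde g_3,
\]
with a known even series $\tilde g_3\in\CS^{\ep-1+\la}$. They are compatible if and only if $\zeta$ solves \eqref{lin} with
\[
g=\pa_tg_2+\tfrac12\kappa\,\pa_m\tilde g_3\in\CS^{\beta+\la-3}.
\]
This series is odd. Applying Lemma \ref{lemm:lin} and Lemma \ref{lemm:series} (2) to each degree separately, we obtain $\zeta$ and $\hat\gamma$. The last equation determines $\hat\phi$.

{\bf Step 4.} Suppose that $U\in U^0+\CU^{1/2}$ and $\mathcal F(U)\in\CV^\la$ for some $\la\ge1/2$. This holds for $U=U^0$ and $\la=1/2$. By Step 3 there is $V\in\CU^\la$ with $P'(U^0)V=-\mathcal F(U)$. Every term of $P(U+V)-P(U)-P'(U^0)V$ contains one factor from $V$ and a further factor from $V$ or from $U-U^0$. So this difference lies in $\CV^{\la+1/2}$. Together with \eqref{Q}, we get $\mathcal F(U+V)\in\CV^{\la+1/2}$.

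Repeating this step produces a formal solution $U\in U^0+\CU^{1/2}$ of $\mathcal F(U)=0$. For it, all $R_i$ and $b_i$ vanish as formal series.

We sum the series for $z,\gamma,\psi,\phi,\pi$ by Lemma \ref{lemm:series} (1). This preserves the parities and the conditions $\psi=0$ at $s=0,1$. The sums satisfy \eqref{asy}, and in particular $z_m>0$ for small $\rho$. Their errors satisfy $R_i\sim0$ and $b_i\sim0$, which means that they are flat. \qed

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof}

{\bf Step 1.} We first cut off the neck of Proposition \ref{prop:flat}. Choose $m_0,t_0>0$ so small that it is defined for $|m|\le3m_0$ and $-3t_0\le t\le0$. Let $\chi_1(m)$ be an even cut-off function, equal to $1$ for $|m|\le m_0$ and to $0$ for $|m|\ge2m_0$. Replace $z$ by
\[
\chi_1(m)\,z(m,t)+(1-\chi_1(m))\,z(m,0).
\]
For $m_0\le|m|\le3m_0$, the function $z$ is smooth up to $t=0$ and $z_m>0$. So after decreasing $t_0$ we still have $z_m>0$.

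Next replace $z(m,t)$ by $z(m,\theta(t))$, where $\theta$ is smooth and nondecreasing, $\theta(t)=t$ for $t\ge-t_0$, and $\theta(t)=-2t_0$ for $t\le-2t_0$. Multiply $\psi,\omega,\pi$ by $\chi_1(m)\chi_2(t)$, where $\chi_2=1$ for $t\ge-t_0$ and $\chi_2=0$ for $t\le-2t_0$.

Nothing has changed near $(m,t)=(0,0)$. The neck now spans the fixed slab $|x_3|\le\ell:=z(3m_0,0)$. It is at rest for $|m|\ge2m_0$ and for $t\le-2t_0$.

{\bf Step 2.} We make the stress condition exact. Add $c_1s(1-s)^2$ to $\psi$, add $c_2(s-1)$ to $\omega$, and add $c_3$ to $\pi$, where $c_i=c_i(m,t)$. At $s=1$ the functions $e,w,\omega$ do not change, while $e_s,w_s,\omega_s$ increase by $c_1A_m/A$, $2c_1/A$, and $c_2$. Hence $b_1,b_2,b_3$ increase by
\[
\frac{2A_mW}Ac_1-c_3,\qquad4Wc_2,\qquad\frac{8W}{A^2}c_1+A_mc_3 .
\]
All three boundary errors therefore become zero if we choose
\[
c_1=-\frac{A^2(b_3+A_mb_1)}{8W^2},\qquad c_2=-\frac{b_2}{4W},\qquad c_3=b_1+\frac{2A_mW}Ac_1 .
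\]
These functions are flat, so the $R_i$ remain flat and \eqref{asy} remains true. Where the neck was at rest, we have $c_1=c_2=0$ and $c_3=\sigma H$.

Let $\Bf_*$ be the right-hand side of \eqref{res}, multiplied by a cut-off function of $s$ that equals $1$ on $[0,1]$ and vanishes for $s\ge3/2$. The fields $r\Be_r$ and $r\Be_\vartheta$ are linear in $x$. On $\{s\le2\}$, every derivative of $m$ and of $s=|x'|^2/A$ with respect to $(x,t)$ is bounded by a negative power of $\rho$. Thus $\Bf_*$ is smooth away from $(x,t)=(0,0)$, and it tends to $0$ at that point together with all its derivatives. So $\Bf_*$ is smooth in the slab for $-3t_0\le t\le0$, and vanishes to infinite order at $(0,0)$.

{\bf Step 3.} We now bring the flat layer, during a time interval $[0,T_1]$, to a position of rest that contains the initial neck. Put $h=d+\ell+2$.

First raise the surface to a graph $x_3=d+G(r)$. Here $G$ is a smooth radial bump supported in $\{r\le1\}$, with $G(0)=2\ell+4$ and $G'<0$ on $(0,1)$. Then apply the maps $(x',x_3)\mapsto(\exp(\varsigma\,l(x_3))\,x',x_3)$ for $0\le\varsigma\le1$. We choose $l\in C_0^\infty((d,d+G(0)))$ so that the final domain coincides in the slab $|x_3-h|\le\ell$ with the initial neck, translated by $h\Be_3$.

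Throughout, we compensate the change of volume by a dent in the surface far from the bump. If the dent is wide enough, its depth is less than $d/2$. We obtain a smooth family of embedded surfaces $\Gamma(t)$, flat outside a bounded set, and we take it to be stationary near $t=0$ and near $t=T_1$.

Let $V_\Bn$ be the normal velocity. The $2$-form $V_\Bn\,dS$ on $\Gamma(t)\cong\BR^2$ has compact support and integral zero. By the Poincar\'e lemma with compact supports, it is the differential of a compactly supported $1$-form, which can be taken smooth in $t$ and zero when $V_\Bn\equiv0$. Extend this $1$-form to a vector field with compact support near $\Gamma(t)$, and let $\Bv_1$ be the curl of the extension. Then $\Bv_1\cdot\Bn=V_\Bn$ on $\Gamma(t)$.

Let $\varrho$ be the signed distance to $\Gamma(t)$, so that $\nabla\varrho=\Bn$. Let $\mathbf g$ be the tangential part of $\BD(\Bv_1)\Bn$, extended with compact support near $\Gamma(t)$. The field
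\[
\Bv_2=\curl\big(\tfrac12\varrho^2\,\nabla\varrho\times\mathbf g\big)=-\varrho\,\mathbf g+O(\varrho^2)
\]
vanishes on $\Gamma(t)$ and satisfies $\BD(\Bv_2)\Bn=-\mathbf g$ there. Hence $\Bv=\Bv_1+\Bv_2$ is solenoidal, vanishes near $S$, transports $\Gamma(t)$, and has zero tangential stress.

{\bf Step 4.} Put $T=T_1+3t_0$. For $T_1\le t<T$ we use in the slab the motion of Steps 1 and 2, translated by $(h\Be_3,T)$, and we keep the remaining fluid at rest. This defines a smooth solenoidal velocity on $[0,T)$ with zero tangential stress. Let $\Theta$ be its flow.

The normal stress condition only prescribes the trace of the pressure, namely $\pi=\Bn\cdot\BD(\Bv)\Bn+\sigma H$. Near $(x_*,T)$ we take the pressure of Step 2. Elsewhere all quantities are smooth up to $t=T$, and we take any smooth function with this trace and with bounded support. A partition of unity joins the two choices without changing the trace.

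Define $\Bf$ in the fluid by the second line of \eqref{NS}. Near $(x_*,T)$ it is the restriction of the translate of $\Bf_*$. Near any other point, the fluid region is smoothly bounded up to $t=T$, and $\Bf$ has a smooth local extension. Another partition of unity gives a compactly supported $\Bf\in C^\infty(\BR^3\times[0,T])^3$. This proves (1) and (2).

In the coordinates of the neck, $z^0$ vanishes only for $m=0$. By homogeneity and \eqref{asy},
\[
\rho\asymp|t|+|z|^{1/\beta},\qquad a=A^{1/2}\asymp\rho^{\alpha/2}.
\]
Since $\alpha/2=\frac32-2\beta$, this proves (3). By \eqref{vel} and \eqref{asy}, we have $|\Bv|\le C\rho^{-\alpha/2}\le C|t|^{-\alpha/2}$ near the singular point. At $s=1$ we have $r\,\Bv\cdot\Be_\vartheta=A\omega\to\kappa$, and taking $m=0$ gives the matching lower bound. This proves (4).

{\bf Step 5.} Finally, let $\sigma=0$. Then the velocity, pressure, and force of Step 2 vanish for $|m|\ge2m_0$ and for $t\le-2t_0$. They can be extended by zero, so the two stages of the construction are independent.

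Before carrying out Step 3, replace these fields by $(c\Bv,c^2\pi,c^3\Bf_*)(cx,c^2t)$ with $c>0$ small, and rescale $\ell$ and $t_0$ accordingly. The equations and the circulation are unchanged. The force in the second stage becomes $O(c^3)$ in $C^n$ and $O(c^{3-2/p-3/q})$ in $L_p(L_q)$.

Now fix $c$ and carry out Step 3 on the time interval $[0,1]$, with a compactly supported pressure that vanishes near both end times. Replace this motion by $T_1^{-1}(\Bv,\pi)(x,t/T_1)$. The boundary conditions still hold. The force in the first stage is $O(T_1^{-1})$ in $C^n$ and $O(T_1^{-1+1/p})$ in $L_p(L_q)$. Choosing first $c$ small and then $T_1$ large proves (5). \qed

\appendix
\section{}

We verify Lemma \ref{lemm:coord}. The definition of $(s,m)$ gives
\[
r^{-1}\pa_r=2A^{-1}\pa_s,\qquad\pa_{x_3}=D_3,\qquad r\,dr\,dx_3=\tfrac12\,ds\,dm .
\]

{\bf Kinematics.} We have $D_tz=w$ and $D_t(sA)=2e\,sA$. So $\Bv$ is the velocity of particles whose coordinates $(s,m,\vartheta)$ change at the rates $(-\psi_m,\psi_s,\omega)$, and $D_t$ is the material derivative. This motion preserves the measure $ds\,dm\,d\vartheta$ and the surface $\{s=1\}$. The field $\Bv$ is smooth on the axis, since $e,\omega,w$ are smooth in $s=|x'|^2/A$.

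{\bf Formula \eqref{res} and the stress condition.} In cylindrical components,
\[
T_{rr}=2e+4se_s-\pi,\quad T_{r\vartheta}=2s\omega_s,\quad T_{r3}=r\Sigma,\quad T_{\vartheta3}=rD_3\omega,\quad T_{33}=N .
\]
The acceleration has the components $r(D_te+e^2-\omega^2)$, $r(D_t\omega+2e\omega)$, and $D_tw$. The first two components of \eqref{res} follow from $(\Delta-r^{-2})(rf)=rLf$. The third follows from $r^{-1}\pa_r(rT_{r3})=2(s\Sigma)_s$.

The vector $\Bn'=2r\Be_r-AA_m\Be_3$ is an outer normal to $\{s=1\}$, and there
\[
(\BT+\sigma H\mathbf I)\Bn'=2rb_1\Be_r+rb_2\Be_\vartheta+Ab_3\Be_3 .
\]

{\bf Formulas \eqref{M2} and \eqref{M3}.} For every function $f$,
\[
D_tf=f_t+(\psi_sf)_m-(\psi_mf)_s,\qquad D_3f=(Af)_m-A_m(sf)_s .
\]
Since $D_3(sA)=0$, it follows that
\begin{align*}
sAR_2&=D_t(sA\omega)-(sA^2D_3\omega)_m-\big(s^2(4\omega_s-AA_mD_3\omega)\big)_s,\\
R_3&=D_tw-(AN)_m-\big(s(2\Sigma-A_mN)\big)_s .
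\end{align*}
Integrating over $0<s<1$ and using $\psi=0$ at $s=0,1$ gives \eqref{M2} and \eqref{M3}.

\end{document}
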